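# Modular tensor categories attached to nilpotent orbits and functions on Slodowy slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prime tensor ideals of tilting modules over a quantum group at a root of unity correspond to nilpotent orbits. We show that the quotient by each of them has an abelian envelope, and we compute its Müger center and its cohomology. For an even nilpotent element the envelope is the equivariantization of a modular tensor category, whose cohomology ring is the ring of functions on the nilpotent Slodowy slice. We also give a product formula for its Frobenius–Perron dimension. For the roots of unity considered here, this proves and extends conjectures of Ostrik and Utiralova. The proof restricts to the slice Bezrukavnikov's description of the cohomology of tilting modules by coherent IC sheaves.

## 1. Introduction.

### 1.1. Tilting modules, nilpotent orbits and tensor categories.

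Fix a simple complex group $G$ of adjoint type, with Lie algebra $\mathfrak g$, nilpotent cone $\mathcal N$, root lattice $\Lambda$ and weight lattice $\hat\Lambda$. Fix a root of unity $q$ of odd order $l$. We require $l$ to exceed the Coxeter number, to be prime to $[\hat\Lambda:\Lambda]$, and to be prime to $3$ in type $G_2$.

Let $\mathcal U$ be the ribbon category of finite dimensional $\Lambda$-graded modules over Lusztig's quantum group, and $\mathcal T\subset\mathcal U$ the subcategory of tilting modules. The small quantum group $u$ has cohomology ring $\mathcal O(\mathcal N)$ [GK]. For $X\in D^b(\mathcal U)$, let $\operatorname{supp}X\subset\mathcal N$ be the support of $\operatorname{Ext}^\bullet_u(X,X)$.

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple, $O$ the orbit of $e$, and $Z\subset G$ the centralizer of the triple. The element $\varepsilon=\exp(\pi ih)$ is central in $Z$. It is trivial exactly when $e$ is even, in particular when $e$ is distinguished. We write $\operatorname{Rep}(Z,\varepsilon)$ for the symmetric category of representations of $Z$, viewed as super vector spaces with parity $\varepsilon$. Set
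$$S=(e+\mathfrak g^f)\cap\mathcal N,\qquad A=\mathcal O(S).$$
The ring $A$ carries the Kazhdan grading, with generators in degrees $\ge2$.

Coulembier, Etingof and Ostrik [CEO] attached to $e$ a prime tensor ideal $\mathcal J_e$ of morphisms in $\mathcal T$. It is the largest tensor ideal which contains $\mathrm{id}_T$ exactly when $e\notin\operatorname{supp}T$. For distinguished $e$ they proved that $\mathcal T/\mathcal J_e$ has an *abelian envelope*, that is, a universal faithful monoidal functor to a tensor category. For other $e$ they obtained a faithful functor to some tensor category, assuming a naturality statement since proved in [C2].

Ostrik and Utiralova [OU] analyzed the envelope for a subregular element of $G_2$ and found a non-semisimple Witt class. For distinguished $e$ they conjectured descriptions of the Müger center, the cohomology and the Frobenius–Perron dimension. We prove the following.

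**Theorem 1.** *Let $e$ be any nilpotent element.*

*a) The category $\mathcal T/\mathcal J_e$ has an abelian envelope $F:\mathcal T/\mathcal J_e\to\mathcal C_e$. It is a ribbon tensor category with enough projectives.*

*b) The Müger center of $\mathcal C_e$ is $\operatorname{Rep}(Z,\varepsilon)$.*

*c) $\operatorname{Ext}^\bullet_{\mathcal C_e}(\mathbf 1,\mathbf 1)\cong A^Z$ as graded algebras.*

**Theorem 2.** *Let $e$ be even. Then $\mathcal C_e$ is the category of $Z$-equivariant objects in a finite ribbon tensor category $\mathcal M_e$ with trivial Müger center. There is a $Z$-equivariant isomorphism of graded algebras*
$$\operatorname{Ext}^\bullet_{\mathcal M_e}(\mathbf 1,\mathbf 1)\cong\mathcal O(S),$$
*and all $\operatorname{Ext}^\bullet_{\mathcal M_e}(X,Y)$ are finitely generated over this algebra.*

**Theorem 3.** *Let $e$ be even and put $t_e=\exp(\pi ih/l)$. If $T\in\mathcal T$ has character $\chi_T$, then $\operatorname{FPdim}(FT)=\chi_T(t_e)$ in $\mathcal M_e$. Moreover,*
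$$\operatorname{FPdim}\mathcal M_e=\delta_e:=l^{\dim\mathfrak g^h}\prod_{\alpha(h)>0}\Big(2\sin\frac{\pi\alpha(h)}{2l}\Big)^{-2},$$
*where $\alpha$ runs over roots. If $e$ is distinguished, then $\operatorname{FPdim}\mathcal C_e=|Z|\,\delta_e$.*

The modular categories $\mathcal M_e$ thus interpolate between $u$-modules ($e=0$) and the Verlinde category ($e$ regular). For $e$ subregular in $G_2$ and $l=7$, the cohomology ring is that of a surface singularity of type $D_4$, and $\delta_e\approx3054.07$.

The conjectures of [OU] also concern other roots of unity and modules with weights in $\hat\Lambda$. We do not treat those cases.

We construct $\mathcal M_e$ for odd $e$ too. It then contains super vector spaces, and $\operatorname{Ext}^\bullet$ will include classes of both parities. The theorems above are deduced from the following one.

**Theorem 4.** *For any $e$ and any $X,Y\in D^b(\mathcal U)$ there are isomorphisms, compatible with composition,*
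$$\operatorname{Ext}^\bullet_u(X,Y)\otimes_{\mathcal O(\mathcal N)}A\;\cong\;\operatorname{Ext}^\bullet_{\mathcal M_e}(FX,FY).$$

### 1.2. The method.

By [B1], indecomposable tilting modules in the principal block come from irreducible exotic sheaves, so their cohomology is that of irreducible perverse coherent sheaves on $\mathcal N$. If such a sheaf has support $\overline O$, its restriction to $S$ is an irreducible representation of $Z$ placed at the point $e$.

We use this irreducibility twice. First, it shows that tilting modules supported on $\overline O$ have no higher Ext's over the slice, so they can serve as the projective objects of an abelian category. Second, it shows that the unit object of that category is simple, which forces rigidity.

The passage from simplicity to rigidity adapts a Perron–Frobenius argument of [KMMZ]; see [St] and [CEO] for its use in the theory of abelian envelopes. Lemma 1 below is a form of Ostrik's prediction about the grading on coherent IC sheaves, confirmed in [AH]. We give a direct proof of it.

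### 1.3. Plan of the paper.

In section 2 we restrict to the slice and state the Generation Lemma. In section 3 we deduce Theorems 4, 1 and 2 from it. Section 4 proves Theorem 3. The Generation Lemma is proved in section 5.

### 1.4. Notations.

We fix a maximal torus $\mathbb T$ of rank $r$ and a system of positive roots for which $h$ is a dominant coweight. The root system is $\Phi$, the Weyl group is $W$, and $W_{\rm aff}=W\ltimes\Lambda$. In the dot action, translations are dilated by $l$. For $\lambda\in\Lambda$, let $w_\lambda$ be the shortest element of $W\lambda\subset W_{\rm aff}$, and let $T_\lambda$ be the indecomposable tilting module of highest weight $w_\lambda\cdot0$.

The Springer resolution is $p:\tilde{\mathcal N}\to\mathcal N$. For $V\in\operatorname{Rep}G$, we write $V^{[l]}\in\mathcal U$ for its Frobenius pull-back and $V_k$ for its $h$-weight spaces. An object is *transparent* if it lies in the Müger center.

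## 2. Tilting modules on a slice: purity, and the Generation Lemma.

### 2.1. Known results.

For $X,Y\in D^b(\mathcal U)$, the space $\operatorname{Ext}^\bullet_u(X,Y)$ is a finitely generated $G$-equivariant $\mathcal O(\mathcal N)$-module, and
$$(\operatorname{Ext}^\bullet_u(X,Y)\otimes V)^G=\operatorname{Ext}^\bullet_{\mathcal U}(X,Y\otimes V^{[l]});$$
see [GK], [AG]. The braiding with $V^{[l]}$ is the flip, and the twist of $V^{[l]}$ is trivial. Hence composition and tensor product of Ext classes are $G$-equivariant and $\mathcal O(\mathcal N)$-bilinear, and the braiding and twist are natural for these classes. It follows that $\operatorname{supp}(X\otimes Y)\subset\operatorname{supp}X=\operatorname{supp}X^*$.

We put $H(X)=\operatorname{Ext}^\bullet_u(\mathbf 1,X)$ and identify $D^b(\mathcal U)$ with $K^b(\mathcal T)$. We use three facts.

**(A)** ([ABG]; [B1], §3.) There is a triangulated functor $\Psi:D^b\mathrm{Coh}^{G\times\mathbb G_m}(\tilde{\mathcal N})\to D^b(\mathcal U)$ commuting with the action of $\operatorname{Rep}G$. It sends $\mathcal O$ to $\mathbf 1$, turns the grading shift into $[1]$, and induces the isomorphism $\mathcal O(\mathcal N)\cong H(\mathbf 1)$. It sends the irreducible exotic sheaf $\mathcal E_\lambda$ to a shift of $T_\lambda$. The multiplicities of Weyl modules in $T_\lambda$ are dimensions of Ext spaces between exotic sheaves, so they do not depend on $l$.

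**(B)** ([B1], §3.2.) An indecomposable $T\in\mathcal T$ has $H(T)\ne0$ if and only if $T=T_\lambda$ with $\lambda$ antidominant. These modules are in bijection with pairs $(O',\mathcal L)$ of an orbit and an irreducible equivariant vector bundle on it. The equivariant module $H(T)$ is the total cohomology of $IC_{O',\mathcal L}$. Away from the boundary of $O'$, it is therefore the direct image of $\mathcal L$.

**(C)** Let $O(\lambda)$ be the orbit attached to the two-sided cell of $w_\lambda$. For antidominant $\lambda$ it is the orbit in (B). Then $\operatorname{supp}T_\lambda=\overline{O(\lambda)}$ ([AHR], §8.4). A complex supported on $p^{-1}(\overline O)$ lies in the triangulated category generated by the grading shifts of the $\mathcal E_\lambda$ with $O(\lambda)\subset\overline O$ ([B2], Theorem 4).

### 2.2. Restriction to the slice.

Set
$$E(X,Y)=\operatorname{Ext}^\bullet_u(X,Y)\otimes_{\mathcal O(\mathcal N)}A .$$
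Give a class of cohomological degree $k$ and $h$-weight $j$ the *degree* $k+j$. The ideal of $S$ is homogeneous for this degree, so $E(X,Y)=\bigoplus_n E^n(X,Y)$ is a graded $Z$-equivariant $A$-module.

The cohomological parity on $E^n$ is $(-1)^n\varepsilon$. Thus the signs in the tensor product of classes of degree zero are those of $\operatorname{Rep}(Z,\varepsilon)$.

The action map $G\times(e+\mathfrak g^f)\to\mathfrak g$ is smooth. So equivariant sheaves on $\mathfrak g$ have no higher Tor's with $\mathcal O(e+\mathfrak g^f)$, and $E$ is cohomological in each variable. A closed $G$-stable subset of $\mathcal N$ meets $S$ if and only if it contains $e$.

Let $\mathcal P\subset\mathcal T$ consist of the modules supported in $\overline O$. It is closed under summands, duals, and tensor product with objects of $\mathcal T$. Recall that $S$ meets $\overline O$ transversally, in the point $e$ alone. So (B) and (C) give:

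$(*)$ *For each $\sigma\in\operatorname{Irr}Z$ there is a unique indecomposable $T_\sigma\in\mathcal P$ with $E(\mathbf 1,T_\sigma)\cong\sigma$. Every other indecomposable $P\in\mathcal P$ has $E(\mathbf 1,P)=0$.*

We write $D$ for $T_\sigma$ when $\sigma$ is trivial.

**Lemma 1.** *Let $P\in\mathcal P$ and $T\in\mathcal T$.*

*a) The space $E(P,T)$ is finite dimensional and concentrated in degree $0$.*

*b) The map $\operatorname{Hom}_{\mathcal U}(P,T)\to E(P,T)^Z$ is onto.*

*Proof.* Since $E(P,T)=E(\mathbf 1,T\otimes P^*)$, it suffices to treat $E(\mathbf 1,T_\sigma)$. By Schur's lemma this space lies in a single degree $n_\sigma$.

The identity of $D$ is nonzero in $E(D,D)$, because $E(\mathbf 1,D)\neq0$. Hence the coevaluation is nonzero in $E^0(\mathbf 1,D\otimes D^*)^Z$. By $(*)$, one of its components $\mathbf 1\to D$ is nonzero in $E^0(\mathbf 1,D)$. This proves (b), and shows that $E(\mathbf 1,D)$ lies in degree $0$.

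For general $\sigma$, choose $V\in\operatorname{Rep}G$ containing $\sigma$. Let $C$ be the minimal complex of tilting modules representing $D\otimes V^{[l]}$. Its terms lie in $\mathcal P$. The contravariant duality of $\mathcal U$ fixes $D\otimes V^{[l]}$ and all tilting modules, so $C^k\cong C^{-k}$. Consider the spectral sequence
$$E^n(\mathbf 1,C^k)\Rightarrow E^{k+n}(\mathbf 1,D\otimes V^{[l]})=V_{k+n}.$$
Its $\sigma$-isotypic part lies in the row $n=n_\sigma$. By minimality, the differential in this row is induced by nilpotent endomorphisms of $T_\sigma$, and these act by zero on $\sigma$.

So the multiplicity of $T_\sigma$ in $C^k$ equals that of $\sigma$ in $V_{k+n_\sigma}$. Also $V_k\cong V_{-k}$ as $Z$-modules. We get a nonzero, finitely supported function of $k$ which is symmetric about both $0$ and $-n_\sigma$. Hence $n_\sigma=0$. $\square$

### 2.3. A triangulated category over the slice.

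Let $a_1,\dots,a_m$ be homogeneous linear coordinates on $e+\mathfrak g^f$ centered at $e$. Their degrees are at least $2$.

Below, $\Pi$ is a parity shift, to be omitted if $\varepsilon=1$. We put $\operatorname{Hom}^n(M,N)=\bigoplus_{j\in\mathbb Z/2}\operatorname{Hom}(M,\Pi^jN[n])$. Thick subcategories are understood to be $\Pi$-stable.

**Proposition 1.** *There is an idempotent complete triangulated category $\mathcal D$, with a dg enhancement linear over $\mathbb C[a_1,\dots,a_m]$, and a functor $X\mapsto\bar X$ from $D^b(\mathcal U)$ to $\mathcal D$ which lifts to dg enhancements, such that:*

*a) $\operatorname{Hom}^\bullet(\bar X,\bar Y)=E(X,Y)$, compatibly with composition;*

*b) $\mathcal D$ is generated, as a thick subcategory, by a single object $\bar L$ with $L\in\mathcal U$.*

*Proof.* Let $U$ be the De Concini–Kac algebra [DP]. It is Noetherian of finite global dimension. The elements $E_\alpha^l,F_\alpha^l,K_i^l-1$ form a homogeneous central regular sequence $(z_i)$ of length $\dim\mathfrak g$, and $u=U/(z_i)$.

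We use the standard model for the derived category of such a quotient ([AvB]; see [NP] for this setting). Represent a bounded complex of graded $u$-modules by a dg module $M$ over the Koszul algebra $U\langle\theta_i\rangle$, $d\theta_i=z_i$, which is bounded and finitely generated projective over $U$. Introduce variables $\xi_i$ of cohomological degree $2$. The complexes
$$\operatorname{Hom}_U(M,N)\otimes\mathbb C[\xi],\qquad\text{with differential }\Big[d+\sum\theta_i\xi_i,\ \cdot\ \Big],$$
form a $\mathbb C[\xi]$-linear dg category computing $\operatorname{Ext}^\bullet_u$. We keep their parts of weight in $l\Lambda$, which carry all the cohomology.

We identify the action of $\xi_i$. It is the obstruction class of a first order deformation of $u$ obtained from $U$. The $l$-center is a Hopf subalgebra, so this deformation is a $u$-comodule algebra. Therefore the class on $X$ is the class on $\mathbf 1$ tensored with $X$.

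By the five-term exact sequence, the kernel of $\operatorname{span}(\xi_i)\to H^2(\mathbf 1)=\mathfrak g^*$ is a quotient of $\operatorname{Ext}^1_U(\mathbb C,\mathbb C)$. This group is zero: the defining relations force a derivation $U\to\mathbb C$ to kill $E_i$ and $F_i$, and then $K_i$. Comparing dimensions gives $\mathbb C[\xi]=\mathcal O(\mathfrak g)$, acting on Ext's as in 2.1.

Now tensor all Hom complexes over $\mathcal O(\mathfrak g)$ with $\mathcal O(e+\mathfrak g^f)$. The result is graded by degree and cohomological parity. Its cohomology is $E$, by the vanishing of Tor's in 2.2. Let $\mathcal D$ be its perfect derived category, and let $\Pi$ be the shift of parity alone. This gives (a).

Up to shifts by $l\Lambda$ there are finitely many simple $\Lambda$-graded $u$-modules. By the tensor product theorem, each is a direct summand of the restriction of a simple object of $\mathcal U$. Shifts by $l\Lambda$ become compositions of $[\pm1]$ and $\Pi$ in $\mathcal D$. This gives (b). $\square$

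For $M\in\mathcal D$, let $M/\!\!/a$ be the tensor product of $M$ with the Koszul complex of $a_1,\dots,a_m$. Call $M$ *finite* if $\operatorname{Hom}^\bullet(M,M)$ is finite dimensional. All Hom's in $\mathcal D$ are finitely generated over $\mathbb C[a]$. So $M/\!\!/a$ is always finite, and $\operatorname{Hom}^\bullet(N,M)$ is finite dimensional whenever $M$ is finite.

### 2.4. Generation Lemma.

Let $\bar{\mathcal P}\subset\mathcal D$ be the closure of $\{\bar P\mid P\in\mathcal P\}$ under sums, summands and $\Pi$. By Lemma 1, its objects are finite and have no Hom's of nonzero degree between them.

**Lemma 2** (Generation Lemma). *Every finite object of $\mathcal D$ lies in the thick subcategory generated by $\bar{\mathcal P}$.*

The proof is in section 5.

## 3. Tensor categories: proofs modulo the Generation Lemma.

### 3.1. Proof of Theorem 4.

Consider the category with objects $P\in\mathcal P$ and morphism spaces $E(P,P')$.

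Let $\mathcal M_e$ be the category of contravariant linear functors from it to finite dimensional vector spaces. If $\varepsilon\ne1$, use super vector spaces and functors compatible with parity. Equivalently, $\mathcal M_e$ is the category of finite dimensional modules over $\bar{\mathcal P}$.

Let $\mathcal C_e$ be the category of such functors $X$ with values in $\operatorname{Rep}(Z,\varepsilon)$, for which the maps $X(P')\otimes E(P,P')\to X(P)$ are $Z$-equivariant. The forgetful functor $\mathcal C_e\to\mathcal M_e$ is exact and faithful, and we omit it from the notation.

Define $F:\mathcal T\to\mathcal C_e$ by $FT=E(-,T)$, and write $\mathbf 1$ for $F\mathbf 1$. Extend $F$ termwise to $D^b(\mathcal U)=K^b(\mathcal T)$. By Lemma 1(a),
$$H^k(FX)(P)=E^k(P,X).\tag{1}$$

We first show that $\bar{\mathcal P}$ has finitely many indecomposables. A finite object $M$ is a summand of $M/\!\!/(a_1^k,\dots,a_m^k)$ for large $k$. So it lies in the thick subcategory generated by $\bar L/\!\!/a$. By Lemma 2, $\bar L/\!\!/a$ lies in the thick subcategory generated by a single $Q\in\bar{\mathcal P}$, and we may assume $Q\cong\Pi Q$.

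Thus $Q$ and $\bar{\mathcal P}$ generate the same thick subcategory, and neither has higher self-extensions. Hence every object of $\bar{\mathcal P}$ is a summand of a sum of copies of $Q$ ([AI], Theorem 2.18). So $\mathcal M_e$ is the category of modules over the finite dimensional algebra $\operatorname{End}(Q)$.

The dg endomorphism algebra of $Q$ has cohomology only in degree zero. We therefore have a functor
$$R\operatorname{Hom}(Q,-):\mathcal D\to D^b(\mathcal M_e).$$
Its composition with $X\mapsto\bar X$ lifts to dg enhancements and takes $T\in\mathcal T$ to the module $FT$. So this composition is $F$. It remains to show that
$$c_M:\operatorname{Hom}^\bullet(M,N)\to\operatorname{Ext}^\bullet\big(R\operatorname{Hom}(Q,M),R\operatorname{Hom}(Q,N)\big)$$
is bijective for all $M,N\in\mathcal D$.

This holds for $M=Q$, hence for all finite $M$, in particular for $M/\!\!/a$. Removing one $a_i$ at a time, it suffices to deduce the claim for $M$ from the claim for the fiber $M'$ of the morphism $a_i$ on $M$. Let $k=\deg a_i\ge2$. We have the exact sequence
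$$\operatorname{Hom}^{n-1}(M',N)\to\operatorname{Hom}^{n-k}(M,N)\to\operatorname{Hom}^n(M,N)\to\operatorname{Hom}^n(M',N)\to\operatorname{Hom}^{n-k+1}(M,N),$$
and the corresponding sequence in $D^b(\mathcal M_e)$. Both sides of $c_M$ vanish for $n\ll0$. The five lemma and induction on $n$ finish the proof. $\square$

### 3.2. The tensor structure.

For $P\in\mathcal P$ and $\sigma\in\operatorname{Rep}Z$ we have $\operatorname{Hom}_{\mathcal C_e}(FP\otimes\sigma,X)=\operatorname{Hom}_Z(\sigma,X(P))$. Since $Z$ is reductive, the objects $FP\otimes\sigma$ are projective generators of $\mathcal C_e$.

**Lemma 3.** *a) For $P\in\mathcal P$ we have $F(P\otimes V^{[l]})\cong\bigoplus_kFP\otimes V_k[-k]$. Every object of $\mathcal C_e$ is a quotient of some $FP'$ with $P'\in\mathcal P$.*

*b) The objects $\mathbf 1\otimes\sigma$, $\sigma\in\operatorname{Irr}Z$, are simple and pairwise non-isomorphic in $\mathcal C_e$.*

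*c) The object $\mathbf 1$ is simple in $\mathcal M_e$.*

*Proof.* a) Represent $P\otimes V^{[l]}$ by a bounded complex $C$ in $\mathcal P$. By (1), the complex of projectives $FC$ has the projective cohomology objects $FP\otimes V_k$. So it splits, and $FP\otimes V_k$ is a summand of $FC^k$. Every $\sigma\in\operatorname{Irr}Z$ occurs in some $V_k$, which gives the second claim.

b) By (a), the exact functors $X\mapsto X(P)^Z$, for indecomposable $P$, jointly detect nonzero objects. By $(*)$, the space $(\mathbf 1\otimes\sigma)(P)^Z$ is a line for $P=T_{\sigma^*}^*$ and is zero for all other indecomposable $P$. The claim follows.

c) The radical of $\mathbf 1$ in $\mathcal M_e$ is $Z$-stable, so it is zero by (b). Also by (b), the $Z$-module of endomorphisms of $\mathbf 1$ in $\mathcal M_e$ is the trivial line. $\square$

The category $\bar{\mathcal P}$ inherits a braided tensor product and duals. An object $Q\in\bar{\mathcal P}$ acts on $\mathcal M_e$ by the exact functor $X\mapsto X(Q^*\otimes-)$. Call a morphism *split* if it is the direct sum of an isomorphism and a zero morphism.

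**Lemma 4.** *For every object $Q$ and morphism $\phi$ of $\bar{\mathcal P}$, the morphism $Q\otimes\phi$ is split.*

*Proof.* Let $\phi:Q'\to Q''$ be nonzero. Its adjoint $Q''^*\otimes Q'\to\mathbf 1$ is onto by Lemma 3(c). So for every $Q_0\in\bar{\mathcal P}$, the composition
$$Q_0\otimes Q''^*\otimes Q'\to Q_0\otimes Q''^*\otimes Q''\to Q_0$$
is a split epimorphism. Let $Q_1,\dots,Q_n$ be the indecomposables of $\bar{\mathcal P}$. We draw two conclusions.

(i) If every $Q_i\otimes\phi$ lies in the radical of $\bar{\mathcal P}$, then $\phi=0$.

(ii) The element $\sum[Q_i]$ acts on the commutative ring $K_0(\bar{\mathcal P})\otimes\mathbb R$ by a matrix with positive entries. (Take $\phi=\mathrm{id}$.)

By (ii) and the Perron–Frobenius theorem, there is $\mathbf r=\sum r_i[Q_i]$ with all $r_i>0$ such that $x\mathbf r=d(x)\mathbf r$ for all $x$. Here $d$ is a ring homomorphism, positive on each $[Q_i]$. Normalize so that $d(\mathbf r)=1$; then $\mathbf r^2=\mathbf r$.

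Any $\phi$ is the direct sum of an isomorphism of some object $Q_\phi$ and a radical morphism $\phi_{\rm rad}$. Put $\nu(\phi)=d(Q_\phi)$, and extend $\nu(Q\otimes\phi)$ linearly in $[Q]$. Then
$$\nu(\mathbf r\otimes\phi)=\nu(\phi)+\nu(\mathbf r\otimes\phi_{\rm rad})\ge\nu(\phi).$$
By (i), equality holds only if $\phi$ is split. For $\phi_i=Q_i\otimes\phi$ we have
$$\sum r_i\,\nu(\mathbf r\otimes\phi_i)=\nu(\mathbf r^2\otimes\phi)=\nu(\mathbf r\otimes\phi)=\sum r_i\,\nu(\phi_i).$$
So equality holds for every $\phi_i$. $\square$

We now follow [BEO], §2. The tensor product of $\bar{\mathcal P}$ extends to a right exact tensor product on $\mathcal M_e$ (Day convolution), with unit $\mathbf 1$. The braiding and twist extend as well, and $F$ preserves all these structures.

For $Q\neq0$ the exact functor $Q\otimes-$ is faithful, because $Q^*\otimes Q\otimes X\to X$ is onto. By Lemma 4, $Q\otimes X$ is projective for every $X$. Thus $Q\otimes X\otimes-$ is exact, and hence so is $X\otimes-$. When the tensor product is exact, cokernels of morphisms between dualizable objects are dualizable. So $\mathcal M_e$ is a finite ribbon tensor category.

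The same construction is $Z$-equivariant. By Lemma 3(a), it makes $\mathcal C_e$ a ribbon tensor category with enough projectives.

*Proof of Theorem 1(a).* We first identify the kernel of $F$. By Theorem 4, $FT=0$ if and only if $e\notin\operatorname{supp}T$. So $\ker F\subset\mathcal J_e$.

Conversely, let $\phi:T\to T'$ satisfy $F\phi\ne0$. Its adjoint gives a monomorphism $\mathbf 1\to F(T'\otimes T^*)$. In a tensor category projective objects are injective, so $FD\to F(D\otimes T'\otimes T^*)$ has a retraction. Lift the retraction to $\mathcal T$ by Lemma 1(b). We obtain an endomorphism of $D$ in the tensor ideal generated by $\phi$. It is not nilpotent, hence it is invertible. Since $e\in\operatorname{supp}D$, we get $\phi\notin\mathcal J_e$.

By [C1], Corollary 4.4.4, a faithful monoidal functor $F$ to a tensor category is an abelian envelope if the following two conditions hold:

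- every object is a quotient of some $FT$;
- every morphism $FT\to FT'$ lies in the image of $F$ after composing with some epimorphism $F(T''\to T)$.

The first is Lemma 3(a). For the second, take an epimorphism $FP\to FT$ with $P\in\mathcal P$. Lemma 1(b) lifts both it and the composition. $\square$

### 3.3. Cohomology.

Theorem 4 identifies $\operatorname{Ext}^\bullet_{\mathcal M_e}(\mathbf 1,\mathbf 1)$ with $A$. Computing with a projective resolution in $\mathcal C_e$ gives a rational action of $Z$ on this algebra, with invariants $\operatorname{Ext}^\bullet_{\mathcal C_e}(\mathbf 1,\mathbf 1)$. Since $\mathcal D$ was not constructed equivariantly, we must compare this action with the geometric one.

**Lemma 5.** *The two actions of $Z$ on $A$ are conjugate under a graded automorphism of $A$.*

*Proof.* Let $V=\mathfrak g$. The tautological endomorphism of $V\otimes\mathcal O_{\mathcal N}$ gives a morphism $V^{[l]}\to V^{[l]}[2]$ in $D^b(\mathcal U)$. Applying $F$ gives an endomorphism $x$ of
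$$\operatorname{Ext}^\bullet_{\mathcal M_e}(\mathbf 1,FV^{[l]})=V\otimes A,$$
which commutes with the categorical action of $Z$. By Theorem 4, $x=e+\sum f_i\otimes a_i$, where $(f_i)$ is the basis of $\mathfrak g^f$ dual to $(a_i)$.

By (1), reduction modulo $A_+$ is the natural map to $\operatorname{Hom}(\mathbf 1,H^\bullet(FV^{[l]}))=V$, and so it is equivariant. Thus $z\in Z$ acts on $V\otimes A$ by $(1+n_z)(z\otimes z)$. Here $n_z\in\operatorname{End}V\otimes A_+$, and $z$ acts on $A$ categorically.

Modulo $A_+^2$, conjugation by $1+n_z$ changes $x$ by an element of $[e,\operatorname{End}V]\otimes A_+$. Hence $\sum f_i\otimes a_i$ is $Z$-invariant in
$$\big(\operatorname{End}V/[e,\operatorname{End}V]\big)\otimes A_+/A_+^2 .$$
By $\mathfrak{sl}_2$-theory, $\mathfrak g^f$ embeds in the first factor. So the two actions agree on $A_+/A_+^2$.

The graded automorphisms which act trivially on $A_+/A_+^2$ form a unipotent group. Since $Z$ is reductive, the two actions are conjugate under this group. $\square$

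This proves Theorem 1(c) and the isomorphism in Theorem 2.

For finite generation it suffices, by rigidity, to treat $\operatorname{Ext}^\bullet(\mathbf 1,Y)$. The image of $\bar{\mathbf 1}/\!\!/a$ in $D^b(\mathcal M_e)$ is a perfect complex, so its Ext's to $Y$ are finite dimensional. Remove the $a_i$ one at a time. At each step, the long exact sequence embeds the cokernel of $a_i$ on the new Ext module into the previous module. The new module is bounded below, so it is finitely generated by the graded Nakayama lemma.

### 3.4. The Müger center.

For $T\in\mathcal T$, the partial trace of the double braiding with $T$ is an endomorphism $z_T$ of the identity functor of $\mathcal U$. On the simple module of highest weight $\lambda$ it equals $\chi_T(q^{2(\lambda+\rho)})$. These scalars form the *central character*. They determine, and are determined by, the dot orbit of $\lambda$ under $W\ltimes\hat\Lambda$. Since $l$ is prime to $[\hat\Lambda:\Lambda]$, two weights in one such orbit which are congruent modulo $\Lambda$ lie in one $W_{\rm aff}$-orbit.

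**Lemma 6.** *Let $T\in\mathcal T$ be indecomposable, with $H(T)=0$. Then for some $V\ne0$, the module $T\otimes V^{[l]}$ is a summand of $M_1^*\otimes M_2$, where $M_1,M_2\in\mathcal U$ have different generalized central characters.*

*Proof.* If $T$ is outside the principal block, take $M_1=\mathbf 1$ and $M_2=T$. Otherwise $T=T_\lambda$ with $\lambda$ not antidominant, by (B). Then $w_\lambda s_\alpha<w_\lambda$ for some simple root $\alpha$.

Allow weights in $\hat\Lambda$ for the moment. The weight $\mu=-\omega_\alpha$ lies on the $s_\alpha$-wall. Let $M$ be the indecomposable tilting module with highest weight in $W\mu$. The module $T$ is a summand of the wall-crossing of the tilting module of highest weight $w_\lambda s_\alpha\cdot0$. Hence it is a summand of $M^*\otimes Y$ for some $Y$ in the block of $\mu$.

The translation of $\mathbf 1$ to the block of $\mu$ is zero. This translation is the component of $M$ in that block. So the highest weight of $M$ is not in $W_{\rm aff}\cdot\mu$, and therefore not in $(W\ltimes\hat\Lambda)\cdot\mu$.

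Choose an irreducible representation $V'$ of the simply connected cover of $G$ such that $M_1=M\otimes V'^{[l]}$ and $M_2=Y\otimes V'^{[l]}$ have weights in $\Lambda$. Then take $V=V'^*\otimes V'$. $\square$

Let $X\in\mathcal M_e$ be simple and transparent. Choose an indecomposable $P\in\mathcal P$ with $X(P)\ne0$.

Suppose that $H(P^*)=0$, and apply Lemma 6 to $P^*$. Since $X$ is transparent, the operators $z_{FT}$ have the same generalized eigenvalues on $FM_2\otimes X$ as on $FM_2$. So $\operatorname{Ext}^\bullet(FM_1,FM_2\otimes X)=0$. By Lemma 3(a), we get $\operatorname{Ext}^\bullet(\mathbf 1,FP^*\otimes X)=0$. This contradicts $X(P)\ne0$.

Thus $H(P^*)\ne0$. Since $FP\neq0$, facts (B) and (C) give $P^*=T_\sigma$ for some $\sigma$. By Lemma 1(b), $FP$ is indecomposable in $\mathcal C_e$, so it is the projective cover of $\mathbf 1\otimes\sigma^*$. Its head in $\mathcal M_e$ is an equivariant quotient, which is semisimple in $\mathcal C_e$ because $Z$ is reductive. So this head is $\mathbf 1\otimes\sigma^*$, and $X$ is $\mathbf 1$ or $\Pi\mathbf 1$.

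These objects have no extensions, since $A$ vanishes in degree $1$. Hence every transparent object of $\mathcal M_e$ is a sum of copies of $\mathbf 1$ and $\Pi\mathbf 1$.

Transparency can be tested against the generators $FP$. So the transparent objects of $\mathcal C_e$ are exactly those which become such sums in $\mathcal M_e$. They are the objects $\mathbf 1\otimes\sigma$ with $\sigma\in\operatorname{Rep}(Z,\varepsilon)$. Theorems 1 and 2 are proved. $\square$

## 4. Characters: Frobenius–Perron dimensions.

In this section $e$ is even. Let $\Phi_0$ be the set of roots vanishing on $h$, and $W_0$ its Weyl group. Put $2d=|\Phi_0|=\operatorname{codim}_{\mathcal N}O$.

We have $t_e^l=1$. By the assumptions on $l$, the roots trivial on $t_e$ are those of $\Phi_0$, and the stabilizer of $t_e$ in $W$ is $W_0$.

The ring $K_0(\mathcal T)\otimes\mathbb C=\mathbb C[\mathbb T]^W$ acts on $K=K_0(\bar{\mathcal P})\otimes\mathbb C$. Define $\operatorname{rk}:K\to\mathbb C$ by $\operatorname{rk}[Q]=\dim\operatorname{Hom}(\mathbf 1,Q)$.

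### 4.1. A multiplicity formula.

Choose $b\in\mathbb C[\mathbb T]^W$ with $b(t_e)=1$ which vanishes to order $>2d$ at all $l$-torsion points outside $Wt_e$. Put $\theta(x)=\operatorname{rk}(bx)$ for $x\in K$.

**Lemma 7.** *For $P\in\mathcal P$ we have $\theta([FP])=\chi_P(t_e)/\delta_e$.*

*Proof.* For a finitely generated graded equivariant $\mathcal O(\mathcal N)$-module $M$, write
$$\sum_k v^k\operatorname{ch}M^k=\frac{k_M(t,v)}{\prod_{\alpha\in\Phi}(1-v^2\alpha(t))},$$
using the cohomological grading. The numerator is a Laurent polynomial. Indeed, this holds for direct images of line bundles on $\tilde{\mathcal N}$, and these generate the Grothendieck group (cf. [B1], §2.2).

The class of $M$ in the equivariant $K$-theory of $\mathfrak g$ is $(1-v^2)^rk_M$. The lowest term of such a class is the equivariant class of the support cycle ([CG], §6.6). So if $M$ is supported on $\overline O$, then
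$$k_M(e^x,-1)=m(M)\,c(x)+O(|x|^{2d+1}).\tag{2}$$
Here $c$ is homogeneous of degree $2d$ and independent of $M$, and $m(M)$ is the generic length along $O$ of $M^{\rm even}$ minus that of $M^{\rm odd}$.

To find $c$, use the derived direct image of the structure sheaf under the Jacobson–Morozov resolution of $\overline O$. It has $m=1$. As $e$ is even, this resolution is the cotangent bundle of a partial flag variety, and the localization formula gives
$$k(t,-1)=\sum_{w\in W/W_0}\ \prod_{\alpha\in w\Phi_0}(1-\alpha(t)).$$
Thus $c=\sum_{w\in W/W_0}\prod_{\alpha\in w\Phi_0}\alpha$. Up to sign this is a sum of squares of real polynomials, so $c\ne0$.

Let $\Delta=\prod_{\alpha\in\Phi}(1-\alpha)$. Compute $\sum v^k\dim(H^k(P)\otimes V)^G$ by Weyl's integration formula and let $v\to-1$. The factor $\Delta/\prod(1-v^2\alpha)$ is bounded on the compact torus and tends to $1$ almost everywhere. So the limit is
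$$|W|^{-1}\int\chi_V(s)\,k_{H(P)}(s,-1)\,ds.$$
The limit is also the Euler characteristic of $\operatorname{Ext}^\bullet_{\mathcal U}(\mathbf 1,P\otimes V^{[l]})$, which equals $|W|^{-1}\int\chi_V(t^l)\chi_P(t)\Delta(t)\,dt$. Since $V$ is arbitrary,
$$k_{H(P)}(s,-1)=l^{-r}\sum_{t^l=s}\chi_P(t)\Delta(t).\tag{3}$$

By Lemma 1 and Theorem 4, $m(H(P))=\dim E(\mathbf 1,P)=\operatorname{rk}[FP]$. Formulas (2) and (3) are linear in $P$, so they apply to $b\cdot[P]$.

Put $s=e^x$. Up to order $2d$, only the points $w(t_e)e^{x/l}$ contribute to (3). Their total contribution is
$$l^{-r-2d}\,\chi_P(t_e)\prod_{\alpha\notin\Phi_0}(1-\alpha(t_e))\cdot c(x)=\frac{\chi_P(t_e)}{\delta_e}\,c(x).$$
Comparing with (2) proves the lemma. $\square$

For indecomposable $P\in\mathcal P$, the class $[FP]$ is a multiple of the sum over one $Z$-orbit of indecomposable projectives of $\mathcal M_e$. Otherwise $\operatorname{End}_{\mathcal M_e}(FP)$ would have a nontrivial invariant idempotent modulo its radical. That idempotent would lift to an invariant one, contradicting Lemma 1(b). Every orbit occurs in this way, so the classes $[FP]$ span $K^Z$. Lemma 7 now gives
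$$\theta([T]x)=\chi_T(t_e)\,\theta(x)\qquad(T\in\mathcal T,\ x\in K^Z).\tag{4}$$

The homomorphism $T\mapsto\operatorname{FPdim}(FT)$ is evaluation at some $t_*\in\mathbb T$. By (1), it sends the class of $V^{[l]}$ to $\dim V$, so $t_*^l=1$. We must show that $t_*\in Wt_e$.

### 4.2. Large primes $l$.

For a set $J$ of simple roots, let $\mathfrak n_J$ be the nilradical of the corresponding parabolic, and let $\varpi_J$ be the product of the positive coroots of its Levi subgroup.

**Lemma 8.** *Fix a dominant coweight $\mu$, and let $J$ be the set of simple roots vanishing on it. For all large primes $l$, there is $T\in\mathcal T$ with $\operatorname{supp}T\subset G\mathfrak n_J$ and $\chi_T(e^{2\pi i\mu/l})\ne0$.*

*Proof.* By Weyl's formula, the value of the Weyl character $\chi_\lambda$ at $e^{2\pi i\mu/l}$ is a nonzero constant times
$$\sum_{w\in W_J\backslash W}\operatorname{sgn}(w)\,\varpi_J(wx)\,e^{2\pi i\langle wx,\mu\rangle/l},\qquad x=\lambda+\rho.\tag{5}$$
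Take $x=\nu+l\eta$, where $\nu\in\Lambda$ is orthogonal to $J$ and $\eta\in\rho+\Lambda$. If (5) vanished for all such $x$, its top degree part in $\eta$ would give
$$\sum_w\operatorname{sgn}(w)\,\varpi_J(w\eta)\,e^{2\pi i\langle\nu,w^{-1}\mu\rangle/l}=0 .$$
For $w\notin W_J$ we have $(\mu,\mu-w^{-1}\mu)>0$. So for large $l$, the character of $\nu$ attached to $w=1$ differs from all the others. This would force $\varpi_J=0$.

Hence $\chi_\lambda(e^{2\pi i\mu/l})\ne0$ for some $\lambda$ with $\langle\lambda+\rho,\alpha^\vee\rangle\in l\mathbb Z$ for all $\alpha\in J$. Every Weyl module linked to such a weight is supported in $G\mathfrak n_J$ ([O]; [BNPP], Chapter 8). The same then holds for the tilting modules of this block, and $\chi_\lambda$ is a linear combination of their characters. $\square$

**Lemma 9.** *For all large primes $l$ we have $t_*\in Wt_e$.*

*Proof.* Lemma 8 with $\mu=h/2$ gives $P\in\mathcal P$ with $\chi_P(t_e)\ne0$. So $\theta\ne0$ on $K^Z$. By (4), $\chi_T(t_e)$ is an eigenvalue of $[T]$ on $K$. Hence $|\chi_T(t_e)|\le\chi_T(t_*)$ for every $T\in\mathcal T$.

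Apply this to the Weyl module with the character of $\mathfrak g$, which is tilting for large $l$:
$$\sum_\alpha\big(1-\operatorname{Re}\alpha(t_*)\big)\le\sum_\alpha\Big(1-\cos\frac{\pi\alpha(h)}l\Big)=O(l^{-2}).$$
So $t_*=e^{2\pi i\mu/l}$ for a coweight $\mu$ bounded independently of $l$. We may take $\mu$ dominant. Expanding the cosines gives $\sum\alpha(\mu)^2\le\sum\alpha(h/2)^2+O(l^{-2})$. Both sums are integers, so $|\mu|\le|h/2|$ for large $l$.

Apply Lemma 8 to this $\mu$, for which there are finitely many possibilities. The resulting $T$ has $\operatorname{FPdim}(FT)\ne0$, so $e\in\operatorname{supp}T\subset G\mathfrak n_J$. Thus a conjugate of $e$ has all its $\mu$-weights $\ge1$.

The cocharacter $h$ is optimal for $e$ in the sense of Kempf and Rousseau (see [P]). This means that any such $\mu$ satisfies $|\mu|\ge|h/2|$, with equality only if $\mu$ is conjugate to $h/2$. Hence $\mu=h/2$. $\square$

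### 4.3. Arbitrary $l$.

**Lemma 10.** *For every $l$ as in 1.1, we have $\chi_T(t_e)\ge0$ for all $T\in\mathcal T$, and $\chi_D(t_e)>0$.*

*Proof.* Let $\varpi$ be the product of the positive coroots of $\Phi_0$, and let $N$ be the number of roots positive on $h$. On $\Lambda\otimes\mathbb R$ define
$$\psi(x)=i^{-N}\sum_{w\in W}\operatorname{sgn}(w)\,\varpi(wx)\,e^{\pi i\langle wx,h\rangle}.$$
As in (5), we have $\chi_\lambda(t_e)=\psi\big(\frac{\lambda+\rho}l\big)/\psi\big(\frac\rho l\big)$. By the denominator formula, $\psi(\rho/l)$ is a positive multiple of $\prod_{\alpha(h)>0}\sin\frac{\pi\alpha(h)}{2l}$, so it is positive.

Let $n_{y,\kappa}$ be the multiplicity of the Weyl module of highest weight $y\cdot0$ in $T_\kappa$. Put
$$\psi_\kappa(x)=\sum_y n_{y,\kappa}\,\psi(yx),$$
where $W_{\rm aff}$ acts by its undilated affine action. By (A), the function $\psi_\kappa$ does not depend on $l$.

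Let $\lambda\in\Lambda$ be such that $x=(\lambda+\rho)/l$ lies in the closed fundamental alcove. The translation of $T_\kappa$ to the block of $\lambda$ is tilting, and its character at $t_e$ is a positive multiple of $\psi_\kappa(x)$. For large primes $l$ this number is $\ge0$, by Lemma 9. These points $x$ are dense in the alcove, so $\psi_\kappa\ge0$ on the whole closed alcove.

For any $l$, a sum of copies of any given indecomposable tilting module is such a translation ([J], E.11; the same proof applies to $\mathcal U$). This proves the first claim.

By (B), $D=T_\kappa$ with $\kappa$ independent of $l$. By Lemma 9, $\psi_\kappa$ is not identically zero. The polynomial $\varpi$ is harmonic and constant in the direction of $h$. So $\psi$, and hence $\psi_\kappa$, is an eigenfunction of the Laplacian with eigenvalue $-\pi^2|h|^2$. Thus $\psi_\kappa$ is nonnegative and superharmonic on the open alcove. By the minimum principle it is strictly positive there, in particular at $\rho/l$. $\square$

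*Proof of Theorem 3.* Let $\mathbf R=\sum_X\operatorname{FPdim}(X)[Q_X]$ be the regular element, where $X$ runs over the simple objects of $\mathcal M_e$ and $Q_X$ is the projective cover. By [EGNO], Chapter 6,
$$[T]\mathbf R=\chi_T(t_*)\mathbf R,\qquad\operatorname{rk}\mathbf R=1,\qquad\operatorname{FPdim}\mathbf R=\operatorname{FPdim}\mathcal M_e .$$
The element $\mathbf R$ is $Z$-invariant. So it is a positive combination of classes $[FP]$, and we can include $[FD]$ among them. Lemmas 7 and 10 give $\theta(\mathbf R)>0$. Then (4) shows that $\chi_T(t_*)=\chi_T(t_e)$ for all $T$. Finally, by Lemma 7,
$$1=b(t_e)\operatorname{rk}\mathbf R=\theta(\mathbf R)=\operatorname{FPdim}(\mathbf R)/\delta_e .$$
For distinguished $e$ the group $Z$ is finite, and equivariantization multiplies the dimension by $|Z|$. $\square$

## 5. Complexes on the nil-cone: proof of the Generation Lemma.

This section uses only 2.1–2.3. Let $\mathcal D'\subset\mathcal D$ be the thick subcategory generated by $\bar{\mathcal P}$. Its objects are finite. Call $N\in\mathcal D$ *good* if every morphism from $N$ to a finite object factors through an object of $\mathcal D'$.

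**Lemma 11.** *For $X\in\mathcal U$ the object $\bar X$ is good.*

*Proof.* Let $V\subset\mathcal O(\mathcal N)$ be a finite dimensional graded $G$-submodule generating the ideal of $\overline O$. Take the minimal equivariant free resolution of $\operatorname{Sym}V/(V)^n$ over $\operatorname{Sym}V$, and let $K_n$ be its base change to $\mathcal O(\mathcal N)$.

The complex $K_n$ has length at most $\dim V$, its term of degree zero is $\mathcal O(\mathcal N)$, and it is acyclic off $\overline O$. There are equivariant chain maps $K_{n+1}\to K_n$ which equal the identity in degree zero.

Put $X_n=\Psi(p^*K_n)\otimes X$. By (A) and (C), $\Psi(p^*K_n)$ lies in the triangulated category generated by $\mathcal P$. Since $\mathcal P$ is a tensor ideal and $X$ is represented by a bounded complex of tilting modules, the same holds for $X_n$. Thus $\bar X_n\in\mathcal D'$, and we have compatible morphisms $\bar X\to\bar X_n$.

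Let $M$ be finite, and set $B=\operatorname{Hom}^\bullet(\bar X,M)$. This is a finite dimensional graded $A$-module. The elements of $V$ vanish at $e$, so they act nilpotently on $B$. The stupid filtrations of the $K_n$ give compatible spectral sequences
$$\operatorname{Ext}^k_{\operatorname{Sym}V}\big(\operatorname{Sym}V/(V)^n,B\big)\Rightarrow\operatorname{Hom}^\bullet(\bar X_n,M),\qquad0\le k\le\dim V .$$
The bound on $k$ is independent of $n$, so we may pass to the direct limit. The left side becomes the local cohomology $H^k_{(V)}(B)$, which is $B$ for $k=0$ and zero otherwise.

Hence $\varinjlim\operatorname{Hom}^\bullet(\bar X_n,M)\to\operatorname{Hom}^\bullet(\bar X,M)$ is bijective. So every morphism $\bar X\to M$ factors through some $\bar X_n$. $\square$

Good objects are closed under shifts, $\Pi$ and summands. We check that they are also closed under extensions. Let $N_1\to N\to N_2$ be a triangle with $N_1,N_2$ good, and let $\phi:N\to M$ with $M$ finite.

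The restriction of $\phi$ to $N_1$ factors through a morphism $Q_1\to M$ with $Q_1\in\mathcal D'$. The cone $M'$ of this morphism is finite. The composition $N\to M'$ factors through $N_2$, hence through a morphism $Q_2\to M'$ with $Q_2\in\mathcal D'$. So $\phi$ lifts to the fiber of $M\to\operatorname{cone}(Q_2\to M')$. By the octahedral axiom this fiber is an extension of $Q_2$ by $Q_1$, so it lies in $\mathcal D'$.

By Proposition 1(b) and Lemma 11, every object of $\mathcal D$ is good. In particular, the identity of a finite object factors through $\mathcal D'$, so that object lies in $\mathcal D'$. $\square$
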